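# Finite energy suffices: uniqueness for the homogeneous Boltzmann equation without angular cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous non-cutoff Boltzmann equation is well posed for every initial probability measure of finite energy. This holds for every angular singularity $\nu=2s\in(0,2)$ and every kinetic exponent $-\nu<\gamma\le2$. No entropy, regularity or additional moment is assumed. At the endpoint $\gamma=-\nu$ we obtain uniqueness for data of finite energy and entropy. Propagation of chaos for Kac's particle system follows under the same hypotheses. The main tools are a stability estimate in a functional of Hellinger–Kantorovich type and a maximum principle for measure solutions.

## 1. Introduction

### 1.1 Setting

We consider $\partial_tf=Q(f,f)$ on $\mathbb R^3$. The collision kernel, symmetrized as usual to $0<\theta\le\pi/2$, satisfies
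$$2\pi B\sin\theta=|v-v_*|^\gamma\beta(\theta),\qquad c_0\theta^{-1-\nu}\le\beta(\theta)\le c_1\theta^{-1-\nu},\tag{1}$$
with $c_0>0$, $0<\nu<2$ and $-\nu\le\gamma\le2$.

Put $z=v-v_*$ and $S=\sin(\theta/2)$. The post-collisional velocities are
$$v'=v-S^2z+\tfrac12\sin\theta\;\Gamma,\qquad v_*'=v+v_*-v',\tag{2}$$
where $\Gamma$ is uniformly distributed on the circle $\{\Gamma\perp z,\ |\Gamma|=|z|\}$. We write $\mathsf E$ for the average over $\Gamma$. Then
$$|v'-v|=S|z|,\qquad |z|/\sqrt2\le|v'-v_*|\le|z|,\qquad \mathsf Ev'=v-S^2z,\qquad \theta^2/5\le S^2\le\theta^2/4,\tag{3}$$
$$|v'|^2=|v|^2+S^2(|v_*|^2-|v|^2)+\zeta,\qquad \mathsf E\zeta=0,\qquad|\zeta|\le\theta|v||v_*|.\tag{4}$$

Define
$$\mathcal A\phi(v,v_*)=\tfrac12|z|^\gamma\int_0^{\pi/2}\mathsf E\big[\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)\big]\beta(\theta)\,d\theta,$$
with value $0$ at $z=0$. For $\phi\in C_b^2$, the average is bounded by $C\min(\|\phi\|_\infty,\|\nabla^2\phi\|_\infty\theta^2|z|^2)$. Hence $\mathcal A\phi$ is continuous and
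$$|\mathcal A\phi|\le C\min\Big(\|\nabla^2\phi\|_\infty|z|^{\gamma+2},\ \|\phi\|_\infty^{1-\nu/2}\|\nabla^2\phi\|_\infty^{\nu/2}|z|^{\gamma+\nu}\Big).\tag{5}$$

Let $\langle v\rangle=(1+|v|^2)^{1/2}$ and $M_p(f)=\int\langle v\rangle^pdf$. Let $\mathcal P_2$ be the set of probability measures with $M_2<\infty$, equipped with the Wasserstein distance $W_2$.

**Definition.** A *weak solution* on $[0,T]$ or $[0,\infty)$ is a weakly continuous family $f_t\in\mathcal P_2$ such that, for all $t$, we have $M_2(f_t)\le M_2(f_0)$, $\int_0^tM_{\gamma+\nu}(f_\tau)\,d\tau<\infty$, and
$$\int\phi\,df_t=\int\phi\,df_0+\int_0^t\!\!\iint\mathcal A\phi\,df_\tau df_\tau\,d\tau\qquad(\phi\in C_b^2).\tag{6}$$

Some energy condition is needed, since for hard potentials there are solutions with increasing energy [17].

The condition on $M_{\gamma+\nu}$ is automatic if $\gamma+\nu\le2$. In general it says only that the integral in (6) converges absolutely. To see this, take $R$ large and $\phi\ge0$ equal to $0$ on $B_R$ and to $1$ off $B_{2R}$. Then $\mathcal A\phi\ge c_R|v|^{\gamma+\nu}$ for $|v_*|\le R$ and $|v|\ge20R$.

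Morimoto, Wang and Yang [19, Theorem 1.2, Remark 1.3 and §4.2] proved that a global weak solution exists for every $f_0\in\mathcal P_2$; see also [16] for $\gamma>0$. They point out that uniqueness is unknown for $\gamma\neq0$.

### 1.2 Previous results

Uniqueness under finite energy alone was known in two settings. One is hard potentials with angular cutoff, by Mischler–Wennberg [18] and, for measures, Lu–Mouhot [16]. The other is Maxwell molecules, by Tanaka [21] and Toscani–Villani [22]. Without cutoff and for $\gamma\ne0$, the known results need more.

* **Hard potentials.** Desvillettes–Mouhot [3] and He [10] assume weighted Sobolev regularity. Fournier–Mouhot [9] treat measures with an exponential moment. Heydecker [11] reduces this to a moment of large order depending on the kernel. The last two results require $\nu<1$ and $\gamma\le1$. The analogous theorem for the Landau equation [7] requires a moment of order greater than $2$.
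* **Moderately soft potentials.** The global results of [6, 9, 26] concern data of finite entropy. Xu [25] proves uniqueness among all measure solutions when $-\nu<\gamma<0$ and $\nu<1$, for data with finite entropy and a moment of order greater than $\gamma^2/(\gamma+\nu)$.
* **Kac's system.** Propagation of chaos is proved in [11] for hard potentials with $\nu<1$ and many moments. For soft potentials it is proved by Fournier–Mischler [8], and with a rate by Liu–Xu–Zhang [15], for data of finite Fisher information.

### 1.3 New results

**Theorem 1 (uniqueness).** Assume (1) and let $f_0\in\mathcal P_2$.

1. If $-\nu<\gamma\le2$, there is exactly one weak solution with datum $f_0$. It conserves energy.
2. If $\gamma=-\nu$, the same holds provided $f_0$ has finite entropy.

Part 1 includes all repulsive inverse power potentials with exponent greater than $2$, and part 2 includes the exponent $2$. Part 1 also contains the whole range of the smoothing theorem [19, Theorem 1.4]. Under the hypotheses of that theorem and (1), its conclusion therefore holds for every weak solution.

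**Theorem 2 (soft potentials).** Let $-\nu<\gamma<0$ and let $f,g$ be weak solutions on $[0,T]$. Then
$$W_2(f_t,g_t)\le\exp\big(Ct^{1+\gamma/\nu}\big)\,W_2(f_0,g_0).$$
If $f_0$ is not a Dirac mass and $0<\lambda<2$, then for all $x$, $r$ and $0<t\le T$,
$$f_t(B(x,r))\le C\,(r/t^{1/\nu})^\lambda.$$
The constants depend on the kernel, the data, $T$ and $\lambda$.

Kac's $N$-particle system has generator
$$\mathcal G_NF(\mathbf v)=\frac1N\sum_{i<j}|v_i-v_j|^\gamma\int_0^{\pi/2}\mathsf E\big[F(\mathbf v^{ij})-F(\mathbf v)\big]\beta\,d\theta,$$
where $\mathbf v^{ij}$ is obtained by applying (2) to $(v_i,v_j)$. A *Kac process* is a càdlàg process of empirical measures $\mu^N_t$, with constant energy, that solves the martingale problem for $\mathcal G_N$ on symmetric functions $F\in C_c^2$. Such processes exist by [5, Theorem 4.5.4], because $\mathcal G_NF$ is continuous and the positive maximum principle holds on each energy sphere.

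**Theorem 3 (continuous dependence and propagation of chaos).** Let $f$ be as in Theorem 1 and let $T<\infty$.

1. If $f^n$ are weak solutions and $W_2(f^n_0,f_0)\to0$, then $\sup_{t\le T}W_2(f^n_t,f_t)\to0$.
2. If $\mu^N$ are Kac processes and $W_2(\mu_0^N,f_0)\to0$ in probability, then $\sup_{t\le T}W_2(\mu^N_t,f_t)\to0$ in probability.

Part 2 applies in particular to independent initial velocities with law $f_0$.

We do not treat very soft potentials $\gamma<-\nu$. For these, see [4, 6, 12], which assume more regular data.

### 1.4 Method

For $\gamma>0$, finite-energy solutions contain speeds of order $R=t^{-1/\gamma}$ at time $t$. Tanaka's coupling amplifies errors at such speeds at rate $R^\gamma=1/t$, which is not integrable.

We compare two solutions by allowing mass to be reweighted as well as transported. This uses a variant of the Hellinger–Kantorovich distance of [2, 13, 14], built from the collision invariants. A discrepancy between collision rates is absorbed by changing the angle in grazing collisions, and by reweighting in all other collisions. The terms of size $R^\gamma$ then cancel by antisymmetry. What remains is a rate $R^{\gamma_1}$ with $\gamma_1<\gamma$, which is integrable in time.

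For $\gamma<0$, we show that every measure solution spreads out fast enough to satisfy the Fournier–Guérin uniqueness criterion [6]. The proof is a maximum principle in the spirit of Silvestre [20], applied to a Morrey norm so that no regularity is needed.

Throughout, $\partial^-y(t)=\limsup_{\epsilon\downarrow0}(y(t)-y(t-\epsilon))/\epsilon$. Gronwall's lemma and ODE comparison hold for continuous functions with this derivative. We use Kantorovich duality in the form [24, Theorem 5.10].

## 2. Two tools

Given two pairs $(v,v_*)$ and $(w,w_*)$, set
$$u=v-w,\quad u_*=v_*-w_*,\quad\tilde z=w-w_*,\quad r=|z|,\quad\tilde r=|\tilde z|,\quad\bar r=r+\tilde r,\quad d=|u|+|u_*|.$$
Choose a unit vector $\mathbf j$ orthogonal to $z$ and $\tilde z$. Put $\Gamma=|z|\,\mathbf j\cos\varphi+(\mathbf j\times z)\sin\varphi$ with $\varphi$ uniform, and define $\tilde\Gamma$ in the same way from $\tilde z$. Then
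$$|\Gamma-\tilde\Gamma|\le|z-\tilde z|\le d.\tag{7}$$
Let $v'$ and $w'$ result from collisions with angles $\theta$ and $\tilde\theta$, and put
$$\Delta(\theta,\tilde\theta)=\mathsf E|v'-w'|^2-|u|^2.$$
The next lemma localizes in angle the couplings of Tanaka [21] and Fournier–Guérin [6].

**Lemma 4.** (a) $\Delta(\theta,\theta)\le S^2(|u_*|^2-|u|^2)$.

(b) Fix $\theta_0\in(0,\pi/2]$. There are maps $\vartheta_\xi:(0,\infty)\to[0,\theta_0]$ for $\xi\ge0$, with $\vartheta_0=0$, such that for $\xi>0$ the image of Lebesgue measure under $\vartheta_\xi$ is $\xi^2\beta\mathbf 1_{(0,\theta_0]}d\theta$. For all $\xi,\tilde\xi\ge0$,
$$\int_0^\infty\Delta(\vartheta_\xi,\vartheta_{\tilde\xi})\,d\tau\le C\theta_0^{2-\nu}Z,\qquad Z:=\bar r^2(\xi-\tilde\xi)^2+(\xi^2+\tilde\xi^2)|u|^2+\xi\tilde\xi|u_*|^2,$$
where $C$ depends only on the kernel.

*Proof.* By (2),
$$\Delta=-2u\cdot(S^2z-\tilde S^2\tilde z)+|S^2z-\tilde S^2\tilde z|^2+\tfrac14\mathsf E|\sin\theta\,\Gamma-\sin\tilde\theta\,\tilde\Gamma|^2.$$
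For equal angles, (7) and $z-\tilde z=u-u_*$ give $\Delta\le S^2\big(-2u\cdot(u-u_*)+|u-u_*|^2\big)$. This is (a).

In general, let $\theta_-\le\theta_+$ be the two angles. Then
$$|S^2z-\tilde S^2\tilde z|\le\theta_+|\theta-\tilde\theta|\bar r+\theta_-^2d,\qquad|\sin\theta\,\Gamma-\sin\tilde\theta\,\tilde\Gamma|\le|\theta-\tilde\theta|\bar r+\theta_-d.$$
Therefore
$$|\Delta|\le C\big[\bar r^2(\theta-\tilde\theta)^2+(\theta^2+\tilde\theta^2)|u|^2+\theta\tilde\theta|u_*|^2\big].\tag{8}$$

Let $H(\theta)=\int_\theta^{\theta_0}\beta$ and $\vartheta_\xi(\tau)=H^{-1}(\tau/\xi^2)$. This map has the stated image measure, so $\|\vartheta_\xi\|_{L^2}\le C\xi\theta_0^{1-\nu/2}$. By (1), $H(\theta)\le C\theta\beta(\theta)$, and hence $|\partial_\xi\vartheta_\xi|\le C\vartheta_\xi/\xi$. It follows that
$$\|\vartheta_\xi-\vartheta_{\tilde\xi}\|_{L^2}\le C\theta_0^{1-\nu/2}|\xi-\tilde\xi|.$$
Integrating (8) gives (b). ∎

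If $\gamma\le0$, then (5) and dominated convergence show that every weak solution conserves momentum and energy. It is therefore $W_2$-continuous. In this case we put
$$J(f)=\sup_x\int|v-x|^\gamma f(dv).$$

We say that a function $a$ is *semiconvex of order $j$* if, on every ball $B_\varrho$ with $\varrho\ge1$, both $|a|$ and its Lipschitz constant are at most $C\varrho^j$, and $a+C\varrho^j|v|^2$ is convex. With a fixed constant, this property is preserved by suprema and by pointwise limits.

For such $a$, (3) gives
$$|z|^\gamma\,\mathsf E[a(v')-a(v)]\ge-C\theta^2P,\qquad P=(|z|^{1+\gamma}+|z|^{2+\gamma})(\langle v\rangle+\langle v_*\rangle)^j.\tag{9}$$
Thus
$$\mathcal La(v,v_*)=|z|^\gamma\int_0^{\pi/2}\mathsf E[a(v')-a(v)]\,\beta\,d\theta$$
is well defined in $(-\infty,\infty]$. We set $\mathcal La=P=0$ on the diagonal, and use the convention $0\cdot\infty=0$.

**Lemma 5.** Let $f$ be a weak solution, $t>0$, and $a$ semiconvex of order $j$. Assume one of the following:

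* $\gamma>0$, and each moment of $f_\tau$ is bounded for $\tau$ near $t$;
* $\gamma\le0$, $j=0$, and $J(f_\tau)$ is bounded for $\tau$ near $t$.

Then
$$\liminf_{\epsilon\downarrow0}\frac1\epsilon\int a\,d(f_t-f_{t-\epsilon})\ge\iint\mathcal La\,df_tdf_t.$$

*Proof.* In either case $\tau\mapsto\iint P\,df_\tau df_\tau$ is finite and continuous near $t$. For $\gamma\le0$, this uses $\iint_{|z|<\eta}|z|^{1+\gamma}df_\tau df_\tau\le\eta J(f_\tau)$.

The mollifications of $a$ satisfy (9) uniformly. By truncation they may be used in (6) on $[t-\epsilon,t]$, and by symmetry $\mathcal A$ may be replaced there by $\mathcal L$. Fatou's lemma gives
$$\int a\,d(f_t-f_{t-\epsilon})\ge\int_{t-\epsilon}^t\iint\mathcal La\,df_\tau df_\tau\,d\tau.$$
By Fatou's lemma again, the nonnegative function $\mathcal La+CP$ is lower semicontinuous. Hence $\tau\mapsto\iint\mathcal La\,df_\tau df_\tau$ is lower semicontinuous, and the claim follows. ∎

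## 3. Moments for hard potentials

In Sections 3 and 4 we assume $0<\gamma\le2$, and constants may depend on a bound for $M_2$.

Moment production is classical [1, 16, 18]. We give a proof because we need it for every weak solution and for the full range of parameters.

Fix a smooth convex function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta'=1$ on $[2,\infty)$. Put
$$\Psi_R(v)=R^2\eta(|v|^2/R^2),\qquad\phi_R=|v|^2-\Psi_R.$$
The function $\phi_R$ is radially nondecreasing, equals $|v|^2$ on $B_R$, and is constant off $B_{2R}$. Moreover $0\le\phi_R\le2R^2$, $|\nabla^2\phi_R|\le C$, and $\mathcal A\Psi_R=-\mathcal A\phi_R$.

**Lemma 6.** Let $\mu\in\mathcal P_2$ satisfy $M_2(\mu)\le E$ and $M_{\gamma+\nu}(\mu)<\infty$. For $R\ge R_0(E)\ge1$,
$$\iint\mathcal A\phi_R\,d\mu\,d\mu\ge cR^{2+\gamma}\mu(|v|\ge4R)-CR^\gamma\mu(|v|\ge R/2).$$

*Proof.* We claim that $\mathcal A\Psi_R\le G(v,v_*)+G(v_*,v)$, where
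$$G(v,v_*)=R^{-\nu}|v|^{\gamma+\nu}\big(C|v_*|^2\mathbf 1_{|v|\ge R/2}-cR^2\mathbf 1_{|v|\ge4R}\big).$$
The lemma follows by integration once $cR^2\ge2CE$.

To prove the claim we may assume $|v_*|\le|v|$, so that $G(v_*,v)\ge0$. There are four cases.

* If $|v|<R/2$, then $\mathcal A\Psi_R=0$.
* If $R/2\le|v|<4R$, then (4), Taylor's formula in $\zeta$ and the convexity of $\eta$ give $\mathcal A\Psi_R\le CR^\gamma|v_*|^2$.
* If $|v|\ge4R$ and $|v_*|\ge R/4$, then (5) gives $|\mathcal A\Psi_R|\le CR^{2-\nu}|v|^{\gamma+\nu}$. This suffices after enlarging the constant $C$ in $G$.
* If $|v|\ge4R$ and $|v_*|<R/4$, then $|v'|\ge2R$. The collisional increment of $\Psi_R$ is therefore $\phi_R(v_*)-\phi_R(v'_*)$. It is nonpositive when $S|z|\ge R/2$. When $S|z|<R/2$, its average is $-S^2(|v|^2-|v_*|^2)$. Integrating over $\theta<R/|z|$ gives $\mathcal A\Psi_R\le-cR^{2-\nu}|v|^{\gamma+\nu}$. ∎

**Lemma 7.** Let $x=\langle v\rangle^2$ and $y=\langle v_*\rangle^2$, with post-collisional values $x',y'$. There are absolute constants $c,C>0$ such that, for all integers $n\ge2$,
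$$\mathsf E[x'^n+y'^n]-x^n-y^n\le\min(1,n\theta^2)\big[-c(x^n+y^n)+Cn\,xy(x+y)^{n-2}\big].$$

*Proof.* Assume $y\le x$ and put $\tau=S^2(x-y)$. By (4), $x'=x-\tau+\zeta$ and $y'=y+\tau-\zeta$, with $|\zeta|\le\theta\sqrt{xy}$. Thus
$$\mathsf E[x'^n+y'^n]\le(x-\tau)^n+(y+\tau)^n+n^2\theta^2xy(x+y)^{n-2}.\tag{10}$$
Let $\epsilon>0$ be a small absolute constant.

*Case $y\ge\epsilon x/n$.* Here $(x+y)^n\le(4n/\epsilon)\,xy(x+y)^{n-2}$, so the negative term can be absorbed by enlarging $C$. If $n\theta^2\le1$, use (10) and convexity. Otherwise use $x'^n+y'^n\le(x+y)^n$.

*Case $y<\epsilon x/n$ and $n\theta^2\le1$.* Here $(x-\tau)^{n-1}\ge\frac34x^{n-1}$ and $y+\tau\le x/4$. Hence
$$(x-\tau)^n+(y+\tau)^n\le x^n+y^n-\tfrac n2x^{n-1}\tau,$$
and (10) gives the claim.

*Case $y<\epsilon x/n$ and $n\theta^2>1$.* Here $|\zeta|\le\sqrt\epsilon\,\theta^2x$, so $x'\le(1-\frac1{10n})x$ and $y'\le0.6x$. Therefore
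$$x'^n+y'^n\le(x+y)\max(x',y')^{n-1}\le(1+\epsilon)e^{-1/20}x^n.\qquad∎$$

**Proposition 8.** Every weak solution conserves energy and has all moments locally bounded for $t>0$. It satisfies
$$\int_0^TM_p(f_t)\,dt\le C_{p,T}\qquad(p<2+\gamma).\tag{11}$$
For each fixed $\gamma_2\in(0,\gamma)$ and all $0<t\le1$,
$$M_4(f_t)\le Ct^{-2/\gamma},\qquad\int\exp\big(c\,(t^{1/\gamma}\langle v\rangle)^{\gamma_2}\big)\,df_t\le C.\tag{12}$$

*Proof. Step 1: conservation and finiteness.* Apply (6) to $\phi_R$ and use Lemma 6. The term $R^\gamma f_t(|v|\ge R/2)$ is at most $4\int_{|v|\ge R/2}|v|^2df_t$, so it is bounded and tends to $0$ as $R\to\infty$. Hence the energy is nondecreasing, and therefore constant. The same inequality gives
$$\int_0^TR^{2+\gamma}f_t(|v|\ge4R)\,dt\le C_T,$$
which implies (11).

By conservation of energy we may rewrite the inequality as
$$\int\Psi_R\,df_{t_2}+c\int_{t_1}^{t_2}R^{2+\gamma}f_t(|v|\ge4R)\,dt\le\int\Psi_R\,df_{t_1}+C\int_{t_1}^{t_2}R^\gamma f_t(|v|\ge R/2)\,dt.$$
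Let $p>2$, multiply by $R^{p-3}$, and integrate over $R\ge R_0$. Since $(|v|^2-2R^2)_+\le\Psi_R\le|v|^2\mathbf 1_{|v|\ge R}$ and $\gamma\le2$, we get
$$M_p(f_{t_2})+\int_{t_1}^{t_2}M_{p+\gamma}\,dt\le C_p\Big(M_p(f_{t_1})+\int_{t_1}^{t_2}M_p\,dt\Big).$$
Starting from (11) and iterating, all moments are locally bounded for $t>0$. In particular, $m_n(t)=M_{2n}(f_t)$ is $C^1$ there.

*Step 2: growth in $n$.* Let $\alpha=2/\gamma_2>1$. We prove by induction on $n\ge1$ that, for a large $K$ independent of $n$,
$$m_n(t)\le\bar m_n(t):=m_1(n!)^\alpha\big(Kt^{-2/\gamma}\big)^{n-1}\qquad(0<t\le1).$$
The case $n=1$ is trivial. By starting at a time $t_0>0$ and then letting $t_0\downarrow0$, we may assume that each moment is bounded up to $t=0$.

In the notation of Lemma 7,
$$\tfrac12x^{\gamma/2}-y^{\gamma/2}\le|z|^\gamma\le2(x^{\gamma/2}+y^{\gamma/2}).$$
For $y\le x$, the binomial formula gives
$$n\,xy(x+y)^{n-2}\le2\sum_{1\le i\le n/2}i\binom nix^{n-i}y^i.$$
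Put $Q=m_{n+\gamma/2}/m_n$. Log-convexity of moments gives $m_{n-i+\gamma/2}\le Qm_{n-i}$ and $Q\ge(m_n/m_{n-1})^{\gamma/2}$. With $\beta_n=\int\min(1,n\theta^2)\beta\,d\theta\ge\beta_1>0$, Lemma 7 yields
$$\frac{m_n'}{m_n}\le\beta_n\Big[-cQ+C+CQ\sum_{1\le i\le n/2}i\binom ni\frac{m_im_{n-i}}{m_n}\Big].$$

Suppose there is a first time $t\le1$ at which $m_n=\bar m_n$. By the induction hypothesis and $\binom ni\ge2^i$, the sum at that time is at most
$$m_1K^{-1}\sum_{i\ge1}i\,2^{(1-\alpha)i}\le C/K.$$
Also $Q\ge K^{\gamma/2}n/t$, because $\alpha\gamma/2\ge1$. For $K$ large we conclude that
$$\frac{m_n'}{m_n}\le-\frac{c\beta_1Q}2<-\frac{2(n-1)}{\gamma t}=\frac{\bar m_n'}{\bar m_n}.$$
This is impossible at a first contact, so the induction closes.

The case $n=2$ is the first bound in (12). Jensen's inequality gives $\int(t^{1/\gamma}\langle v\rangle)^{n\gamma_2}df_t\le C^nn!$, and summing over $n$ gives the second. ∎

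## 4. Uniqueness for hard potentials

### 4.1 The functional

For $\Lambda\ge4$, put
$$\omega(v)=\Lambda+|v|^2,\qquad k(v,w)=\Lambda+v\cdot w-\Lambda|v-w|^2.$$
A *plan* between $f,g\in\mathcal P_2$ is a finite measure $\pi$ on the points $y=(v,w,p,q)\in\mathbb R^6\times[0,\infty)^2$ such that $p^2\pi$ has $v$-marginal $f$ and $q^2\pi$ has $w$-marginal $g$. Define
$$\mathsf c(y)=\Lambda(p-q)^2+|pv-qw|^2+2\Lambda pq|v-w|^2=p^2\omega(v)+q^2\omega(w)-2pq\,k(v,w),$$
$$D_\Lambda(f,g)=\inf_\pi\int\mathsf c\,d\pi.$$

The functional $D_\Lambda$ is nondecreasing in $\Lambda$. If $|\phi|\le1$ and $\phi$ is $1$-Lipschitz, then $|p^2\phi(v)-q^2\phi(w)|\le|p^2-q^2|+pq|v-w|$. By Cauchy–Schwarz,
$$\Big|\int\phi\,d(f-g)\Big|\le C\,D_\Lambda(f,g)^{1/2},\tag{13}$$
with an absolute constant.

If $k(v,w)>0$, then $|v-w|\le1+\frac12\max(|v|,|w|)$. Consequently
$$\rho:=1+|v|+|w|\le5\min(\langle v\rangle,\langle w\rangle).\tag{14}$$

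We work with a regularized dual problem. For $0<\delta<1$ let $k_\delta=\max(k,\delta)$. Call a pair of positive Borel functions $(a,b)$ *admissible* if $a(v)b(w)\ge k_\delta(v,w)^2$ for all $v,w$. Set
$$\Omega=\int\omega\,d(f+g),\qquad\Sigma=\inf_{(a,b)\text{ admissible}}\Big(\int a\,df+\int b\,dg\Big),\qquad D^\delta=\Omega-\Sigma+2\delta.$$

**Lemma 9.** Let $f,g$ have finite moments of all orders. The infimum $\Sigma$ is attained by functions $a,b$ that are semiconvex of order $4$, with constants depending only on $\Lambda,\delta,\Omega$. There is a plan $\pi$ with
$$D_\Lambda\le\int\mathsf c\,d\pi\le D^\delta\le D_\Lambda+2\delta,\tag{15}$$
such that $\pi$-almost every point is of one of the following two types.

* *Matched:* $pq=1$ and $p^2a(v)=q^2b(w)=k(v,w)>0$.
* *Unmatched:* $v=w$, and either $q=0$ and $v$ is a global minimum of $a$, or $p=0$ and $w$ is a global minimum of $b$.

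*Proof.* The pair $(\omega,\omega)$ is admissible, so we need only consider pairs of value at most $\Omega$. Integrating $a(v)b(w)\ge\delta^2$ in one variable shows that such pairs satisfy $a,b\ge\delta^2/\Omega$.

Replace $a$ by $\sup_wk_\delta(\cdot,w)^2/b(w)$, and then $b$ by $\sup_vk_\delta(v,\cdot)^2/a(v)$. This lowers both functions and preserves admissibility. By (14) and $\nabla_v^2(k_+^2)\ge-4\Lambda k_+$, the functions $k_\delta(\cdot,w)^2=\max(k_+^2,\delta^2)$ are semiconvex of order $4$, uniformly in $w$. So are the new $a$ and $b$. The Arzelà–Ascoli theorem and dominated convergence give a minimizer.

Comparison with the pairs $(\tau a,b/\tau)$ shows that $\int a\,df=\int b\,dg=\Sigma/2$.

Consider the continuous cost $\chi=\log\big(a(v)b(w)/k_\delta^2\big)\ge0$. If $\phi,\psi\in C_b$ and $\phi(v)+\psi(w)\le\chi$, then $(ae^{-\tau\phi},be^{-\tau\psi})$ is admissible for $0\le\tau\le1$. Differentiating at $\tau=0$ gives
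$$\int\phi a\,df+\int\psi b\,dg\le0.$$
By Kantorovich duality, there is a coupling $\Pi$ of the measures $af$ and $bg$ concentrated on $\{\chi=0\}$.

Put $m=\Pi/k_\delta$, $p^2=k_\delta/a$ and $q^2=k_\delta/b$. This defines a plan with $pq=1$. Its total mass is at most $\frac12\int(p^2+q^2)\,dm=1$. The points with $k>\delta$ are matched.

At a point with $k\le\delta$ we have $a(v)b(w)=\delta^2$. By admissibility, $v$ minimizes $a$ and $w$ minimizes $b$. Replace each such point by the two points $(v,v,p,0)$ and $(w,w,0,q)$. The resulting plan $\pi$ has cost
$$\Omega-2\int_{k>\delta}k\,dm\le\Omega-\Sigma+2\delta.$$

Finally, every plan $\pi'$ satisfies $\Sigma=\int(p^2a+q^2b)\,d\pi'\ge2\int pq\,k\,d\pi'$. Hence $\Omega-\Sigma\le D_\Lambda$. ∎

### 4.2 The stability estimate

Set
$$\kappa=\min(\gamma,2-\nu),\qquad\gamma_1=\gamma-\kappa^2/8\in[3\gamma/4,\gamma).$$

**Proposition 10.** Let $f,g$ be weak solutions, let $0<t_1<t_2$, and let $\Lambda=R^{\kappa/4}\ge4$. Then
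$$D_\Lambda(f_{t_2},g_{t_2})\le e^{CR^{\gamma_1}(t_2-t_1)}\Big(D_\Lambda(f_{t_1},g_{t_1})+C(t_2-t_1)\,\mathcal T\Big),$$
where
$$\mathcal T=\sup_{t_1\le t\le t_2}\int_{5\langle v\rangle>R}\langle v\rangle^6\,d(f_t+g_t).$$
The constant $C$ depends only on the kernel and on $M_2(f_0)+M_2(g_0)$.

*Proof.* By Proposition 8, $\Omega$ is constant in time. The uniform bounds on the minimizers in Lemma 9 show that $D^\delta(t)=D^\delta(f_t,g_t)$ is continuous on $[t_1,t_2]$. In view of (15), it suffices to prove
$$\partial^-D^\delta\le CR^{\gamma_1}D^\delta+C\mathcal T\tag{16}$$
with $C$ independent of $\delta$.

Fix $t$ and take $a,b,\pi$ from Lemma 9. The pair $(a,b)$ is also admissible at earlier times. Lemma 5 therefore gives
$$\partial^-D^\delta\le-\iint I\,\pi(dy)\,\pi(dy_*),\qquad I=p^2p_*^2\,\mathcal La(v,v_*)+q^2q_*^2\,\mathcal Lb(w,w_*).\tag{17}$$
If $y$ is unmatched, then $I\ge0$ by the minimum property. In Steps 1 and 2, the point $y$ is matched and $y_*$ is of either type.

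We use the notation of Section 2, together with
$$h=(p-q)^2,\qquad n=pq|u|^2,\qquad\sigma=p^2+q^2,$$
$$\xi=p_*r^{\gamma/2},\qquad\tilde\xi=q_*\tilde r^{\gamma/2},\qquad e=|v_*|^2-|v|^2,\qquad\tilde e=|w_*|^2-|w|^2.$$
A star denotes evaluation at $y_*$, and $k'=k(v',w')$.

**Step 1: splitting the angles.** Let
$$\ell=1+\rho/\sqrt\Lambda,\qquad\theta_0=\min(\pi/2,\ \ell/\bar r),\qquad\mu=\int_0^{\pi/2}S^2\beta\,d\theta,\qquad\mu_0=\int_0^{\theta_0}S^2\beta\,d\theta.$$
Note that $\mu_0\le C\theta_0^{2-\nu}$. Write $I=I_>+I_<$ for the contributions of $\theta>\theta_0$ and $\theta\le\theta_0$.

Since $2k=2\Lambda+|v|^2+|w|^2-(2\Lambda+1)|u|^2$, formula (4) gives
$$2\mathsf E[k'-k]=S^2e+\tilde S^2\tilde e-(2\Lambda+1)\Delta(\theta,\tilde\theta),\tag{18}$$
$$2(k_*-k)=e+\tilde e-(2\Lambda+1)(|u_*|^2-|u|^2).\tag{19}$$
For equal angles, Lemma 4(a) therefore yields $\mathsf E[k'-k]\ge S^2(k_*-k)$.

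For $\theta>\theta_0$ we use equal angles. By admissibility and the matching relations,
$$\xi^2p^2\big(a(v')-a(v)\big)+\tilde\xi^2q^2\big(b(w')-b(w)\big)\ge2\xi\tilde\xi(k'-k)-(\xi-\tilde\xi)^2k.$$
Hence
$$I_>\ge2(\mu-\mu_0)\,\xi\tilde\xi(k_*-k)-k(\xi-\tilde\xi)^2\int_{\theta_0}^{\pi/2}\beta\,d\theta.$$
The last term vanishes if $\theta_0=\pi/2$. Otherwise $k\le\Lambda\ell^2=\Lambda\bar r^2\theta_0^2$, so that term is at most $C\Lambda\theta_0^{2-\nu}Z$ in size. Using (19) in the term containing $\mu_0$, we get
$$I_>\ge2\mu\,\xi\tilde\xi(k_*-k)-\mu_0\,\xi\tilde\xi(e+\tilde e)-C\Lambda\theta_0^{2-\nu}Z.$$

For $\theta\le\theta_0$ we use the angles $\vartheta_\xi,\vartheta_{\tilde\xi}$ of Lemma 4(b). This change of variables absorbs the rates $\xi^2$ and $\tilde\xi^2$, so
$$I_<=\int_0^\infty\mathsf E\big[p^2a(v')+q^2b(w')-2k\big]\,d\tau\ge\int_0^\infty2\mathsf E[k'-k]\,d\tau.$$
By (18) and Lemma 4(b),
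$$I_<\ge\mu_0(\xi^2e+\tilde\xi^2\tilde e)-C\Lambda\theta_0^{2-\nu}Z.$$

Adding the two bounds gives
$$I\ge2\mu\,\xi\tilde\xi(k_*-k)+\mu_0(\xi-\tilde\xi)(\xi e-\tilde\xi\tilde e)-C\Lambda\theta_0^{2-\nu}Z.\tag{20}$$

**Step 2: the remainders.** We have $|r^{\gamma/2}-\tilde r^{\gamma/2}|\le C\bar r^{\gamma/2-1}d$, and
$$|\xi-\tilde\xi|\le\sqrt{h_*}\,\bar r^{\gamma/2}+\sqrt{p_*q_*}\,|r^{\gamma/2}-\tilde r^{\gamma/2}|.$$
Therefore
$$Z\le C\bar r^\gamma\big(\bar r^2h_*+\sigma_*|u|^2+n_*\big).$$

Next write $(\xi-\tilde\xi)(\xi e-\tilde\xi\tilde e)=E_1+E_2$, where
$$E_1=(p_*-q_*)(p_*r^\gamma e-q_*\tilde r^\gamma\tilde e),\qquad E_2=p_*q_*(r^{\gamma/2}-\tilde r^{\gamma/2})(r^{\gamma/2}e-\tilde r^{\gamma/2}\tilde e).$$
Note that $e=-z\cdot(v+v_*)$ and $|\rho-\rho_*|\le\bar r\le\rho+\rho_*$. Hence, for $0\le j\le2$,
$$|r^je-\tilde r^j\tilde e|\le C\bar r^j(\rho+\rho_*)\,d.$$
It follows that
$$|E_1|\le C\bar r^\gamma\big[(\rho+\rho_*)^2h_*+p_*q_*d^2\big],\qquad|E_2|\le Cp_*q_*\,\bar r^{\gamma-1}(\rho+\rho_*)\,d^2.$$
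If $\bar r>1/2$, we bound $E_2$ using $(\rho+\rho_*)/\bar r\le5\min(\rho,\rho_*)$. If $\bar r\le1/2$, then $\mu_0=\mu$, and we keep $E_2$ as it is.

Thus (20) gives
$$I\ge\mathcal N-C\Lambda\,\theta_0^{2-\nu}\bar r^\gamma\Big[\sigma(\rho^2+\rho_*^2)h_*+\sigma_*\rho_*n+\sigma\rho\,n_*\Big],\tag{21}$$
where
$$\mathcal N=\mu\,pq\,\big[2\xi\tilde\xi(k_*-k)+E_2\mathbf 1_{\bar r\le1/2}\big].$$
Inequality (21) also holds for unmatched $y$, since then $\mathcal N=0$ and $I\ge0$.

**Step 3: integration.** The function $\mathcal N$ is $pq\,p_*q_*$ times a function of polynomial growth that changes sign when $y$ and $y_*$ are exchanged. Hence
$$\iint\mathcal N\,d\pi\,d\pi=0.$$

Inequality (14) holds $\pi$-almost everywhere, so $\int\sigma\rho^2d\pi\le C$. Moreover
$$|p-q|\min(|v|,|w|)\le|pv-qw|+\sqrt{pq}\,|u|.$$
Together with (14) and (15), this gives
$$\int\big[(\Lambda+\rho^2)h+\Lambda n\big]\,d\pi\le CD^\delta.\tag{22}$$

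On the set $\{\max(\rho,\rho_*)>R\}$ we have $\Lambda\le\max(\rho,\rho_*)$. The error term in (21) is then at most $C\sigma\sigma_*\max(\rho,\rho_*)^6$, and by (14) its integral is at most $C\mathcal T$.

On the set $\{\rho,\rho_*\le R\}$, the inequalities $\kappa\le2-\nu$ and $\kappa\le\gamma$ give
$$\theta_0^{2-\nu}\bar r^\gamma\le C\ell^\kappa\bar r^{\gamma-\kappa}\le C\min\big(R^\gamma\Lambda^{-\kappa/2},\ \rho^2R^{\gamma-\kappa}\big).$$
Use the second bound for the term $\sigma\rho_*^2h_*$ in (21), and the first bound for the other three terms. By (22), the integral of the error over this set is at most
$$C\big(R^\gamma\Lambda^{-\kappa/2}+\Lambda R^{\gamma-\kappa}\big)D^\delta\le CR^{\gamma_1}D^\delta.$$
With (17), this proves (16). ∎

### 4.3 Proof of Theorem 1 for $\gamma>0$

Let $f,g$ be weak solutions with $f_0=g_0$. Since energy is conserved, the argument can be restarted at any time. It therefore suffices to prove $f_t=g_t$ for $t\le1$.

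**The initial layer.** We first show that
$$D_{\Lambda(\tau)}(f_\tau,g_\tau)\to0\quad\text{as }\tau\downarrow0,\qquad\text{provided }\Lambda(\tau)\,\tau^{\kappa/(2\gamma)}\to0.\tag{23}$$
By (12) and interpolation, $M_{\gamma+\nu}\le M_{2+\gamma-\kappa}\le C\tau^{-1+\kappa/\gamma}$ at time $\tau$. Then (5) and (6) give
$$\Big|\int\phi\,d(f_\tau-g_\tau)\Big|\le C\tau^{\kappa/\gamma}\|\phi\|_{C^2}.$$
Mollify bounded Lipschitz test functions at scale $\tau^{\kappa/(2\gamma)}$ and apply Kantorovich duality. This gives a coupling $\Pi_\tau$ of $f_\tau$ and $g_\tau$ with
$$\int\min(1,|v-w|)\,d\Pi_\tau\le C\tau^{\kappa/(2\gamma)}.$$
Build a plan from $\Pi_\tau$ as follows. Where $|v-w|\le1$, use the point $(v,w,1,1)$. Elsewhere use the two points $(v,v,1,0)$ and $(w,w,0,1)$. Then
$$D_\Lambda(f_\tau,g_\tau)\le C\Lambda\tau^{\kappa/(2\gamma)}+\int_{|v-w|>1}(|v|^2+|w|^2)\,d\Pi_\tau.$$
Weak continuity and conservation of energy make $|v|^2$ uniformly integrable under $f_\tau$ and $g_\tau$. So the last integral tends to $0$, which proves (23).

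**Iteration over dyadic times.** Fix $t\le1$, $\gamma_2\in(\gamma_1,\gamma)$ and a large number $L$. Put
$$t_j=2^{-j}t,\qquad R_j=L\,t_j^{-1/\gamma_2},\qquad\Lambda_j=R_j^{\kappa/4},\qquad d_j=D_{\Lambda_j}(f_{t_j},g_{t_j}).$$
Since $\gamma_2>\gamma/2$, (23) shows that $d_j\to0$ for each fixed $L$.

By (12), the tail term of Proposition 10 on $[t_{j+1},t_j]$ satisfies
$$\mathcal T_j\le Ct_j^{-6/\gamma}\exp\big(-cL^{\gamma_2}t_j^{-(1-\gamma_2/\gamma)}\big)\le Ce^{-c'L^{\gamma_2}},$$
with constants independent of $j$ and $L$. Proposition 10 and $\Lambda_j\le\Lambda_{j+1}$ give
$$d_j\le\exp\big(CL^{\gamma_1}t_j^{1-\gamma_1/\gamma_2}\big)\big(d_{j+1}+Ct_je^{-c'L^{\gamma_2}}\big).$$
The series $\sum_jt_j^{1-\gamma_1/\gamma_2}$ converges. Iterating and using $d_j\to0$, we obtain
$$d_0\le C\exp\big(CL^{\gamma_1}-c'L^{\gamma_2}\big).$$
The right side tends to $0$ as $L\to\infty$. By (13), $f_t=g_t$. ∎

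## 5. Soft potentials

### 5.1 Non-concentration

**Proposition 11.** Let $-\nu\le\gamma<0$ and $0<\lambda<2$. Let $f$ be a weak solution such that, for some $r_1>0$ and $\delta<1$,
$$f_t(B(x,r_1))\le\delta\qquad(x\in\mathbb R^3,\ 0\le t\le T).\tag{24}$$
If $\gamma=-\nu$, assume also that $\delta\le\delta_*$, where $\delta_*\in(0,\frac12)$ depends only on the kernel and $\lambda$. Then
$$f_t(B(x,r))\le\big(C_1+C_2t^{-\lambda/\nu}\big)r^\lambda\qquad(x\in\mathbb R^3,\ r>0,\ 0<t\le T).$$
The constants depend only on the kernel, $\lambda$, $r_1$ and $\delta$. If $\gamma=-\nu$, then $C_2$ is independent of $r_1$ and $\delta$.

*Proof.* Fix $\psi_0\in C_c^\infty(B_2)$ with $0\le\psi_0\le1$ and $\psi_0=1$ on $B_1$. For $r_0>0$ define
$$N(t)=\max_{x\in\mathbb R^3,\ r\ge r_0}\ r^{-\lambda}\int\psi_0\Big(\frac{v-x}r\Big)f_t(dv).$$
The maximum is attained, and $N$ is Lipschitz by (5).

Fix $t$ and a maximizer $(x,r)$. Write $f=f_t$, $\psi=\psi_0((\cdot-x)/r)$ and $U=\int\psi\,df=Nr^\lambda$. Then
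$$r\le N^{-1/\lambda},\qquad\partial^-N\le r^{-\lambda}\iint\mathcal A\psi\,df\,df.$$
Maximality gives
$$\int\psi(v+h)\,f(dv)\le U\quad(h\in\mathbb R^3),\qquad f(B(x,\varrho))\le(\varrho/r)^\lambda U\quad(\varrho\ge r).\tag{25}$$

We also need a bound for jumps from far away. The point $v'$ lies on the sphere with diameter $[v,v_*]$. By (1), its jump rate has density at most $C|z|^{\gamma+\nu}|v'-v|^{-2-\nu}$ with respect to area on that sphere. Any sphere meets $B(x,2r)$ in area at most $Cr^2$. Thus
$$0\le\mathcal L\psi(v,v_*)\le C|z|^{\gamma+\nu}r^2|v-x|^{-2-\nu}\qquad\text{if }|v-x|\ge4r.\tag{26}$$

Let $K\ge40$ and $A\ge4K$ be constants to be chosen, and put $\mathcal B=B(x,Ar)$. Outside $\mathcal B\times\mathcal B$ the function $\mathcal L\psi$ vanishes near the diagonal, so it is integrable there. By symmetry,
$$\iint\mathcal A\psi=\iint_{\mathcal B\times\mathcal B}\mathcal A\psi+\iint_{v\notin\mathcal B,\ v_*\in\mathcal B}\mathcal L\psi+\iint_{v_*\notin\mathcal B}\mathcal L\psi,$$
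all integrals being against $f\otimes f$.

**Nearby partners.** By (3), only pairs with $|z|\le2Ar$ contribute to the first two terms. Using (5), (25) and (26), their sum is at most
$$C_A\,r^{\gamma}\,U f(\mathcal B).\tag{27}$$

**Distant partners.** Fix $v_*$ with $d:=|x-v_*|\ge Ar$. Put
$$\Xi=d^{\gamma+\nu}r^{-\nu}U,\qquad\theta_1=Kr/d\le1/4.$$
We claim that, for suitable $K$ and $A$,
$$\int\mathcal L\psi(v,v_*)\,f(dv)\le-c\,\Xi.\tag{28}$$
Whenever $v$ or $v'$ lies in $B(x,2r)$, (3) gives $d/2\le|z|\le2d$ and $\theta d/5\le|v'-v|\le\theta d$.

*Angles $\theta>\theta_1$.* The loss term contributes at most $-cK^{-\nu}\Xi$. Only points with $|v-x|\ge Kr/10$ contribute to the gain term. By (25), (26) and a dyadic decomposition, the gain is at most $CK^{\lambda-2-\nu}\Xi$. Since $\lambda<2$, we can fix $K$ so large that the total contribution of these angles is at most $-\frac c2K^{-\nu}\Xi$.

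*Angles $\theta\le\theta_1$.* Let $h=v'-v$, and let $h_0$ be the jump in (2) with $z$ replaced by $x-v_*$. The law of $h_0$ does not depend on $v$. Hence (25) gives
$$\int d^\gamma\,\mathsf E[\psi(v+h_0)-\psi(v)]\,f(dv)\le0.$$
It remains to estimate the error made in this replacement. Both the true and the replaced integrands vanish unless $|v-x|\le2Kr$. For such $v$, the coupling (7) gives
$$|h|,|h_0|\le\theta d\le Kr,\qquad|h-h_0|\le Kr\theta,\qquad|\mathsf E(h-h_0)|\le Kr\theta^2.$$
Also $\big||z|^\gamma-d^\gamma\big|\le CKr\,d^{\gamma-1}$. We use the formula
$$\mathsf E[\psi(v+h)-\psi(v)]=\nabla\psi(v)\cdot\mathsf Eh+\int_0^1(1-\tau)\,\mathsf E\,\nabla^2\psi(v+\tau h)[h,h]\,d\tau$$
and $\|\nabla^j\psi\|_\infty\le Cr^{-j}$ for $j\le3$. Each of the two averages is $O(\theta^2d^2/r^2)$, and their difference is $O(K^2\theta^2d/r)$. Therefore
$$\Big||z|^\gamma\mathsf E[\psi(v+h)-\psi(v)]-d^\gamma\mathsf E[\psi(v+h_0)-\psi(v)]\Big|\le CK^2\theta^2d^{\gamma+1}/r.$$
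Integrate this against $\beta\,d\theta$ over $(0,\theta_1]$ and against $f$ over $B(x,2Kr)$. The error is at most $C_K(r/d)\,\Xi\le C_KA^{-1}\Xi$. Choosing $A$ large proves (28).

**Conclusion.** By (27) and (28),
$$\partial^-N\le r^{-\nu}N\Big[-c\int_{\mathcal B^c}|x-v_*|^{\gamma+\nu}f(dv_*)+Cr^{\gamma+\nu}f(\mathcal B)\Big],$$
where $c$ and $C$ depend only on the kernel and $\lambda$.

If $N$ is large, then $r\le N^{-1/\lambda}$ is small and $Ar\le r_1$. By (24), the bracket is then at most
$$-c(1-\delta)r_1^{\gamma+\nu}+C\delta r^{\gamma+\nu}.$$
This is at most $-c_2:=-\frac c2(1-\delta)r_1^{\gamma+\nu}$. For $\gamma+\nu>0$ this holds because $r$ is small, and for $\gamma+\nu=0$ because $\delta\le\delta_*$.

Thus $\partial^-N\le-c_2N^{1+\nu/\lambda}$ whenever $N\ge C_1$, where $C_1$ is independent of $r_0$. ODE comparison gives
$$N(t)\le C_1+(c_2\nu t/\lambda)^{-\lambda/\nu}.$$
Let $r_0\downarrow0$. At the endpoint $c_2\ge c/4$, which gives the last assertion. ∎

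Choose $\lambda\in(|\gamma|,2)$ and write $\bar N=C_1+C_2t^{-\lambda/\nu}$. Under the hypotheses of Proposition 11,
$$J(f_t)\le r_1^\gamma+|\gamma|\int_0^\infty\varrho^{\gamma-1}\min(\delta,\bar N\varrho^\lambda)\,d\varrho\le C_3+C_4\,\delta^{1-|\gamma|/\lambda}\,t^{\gamma/\nu}.\tag{29}$$
If $\gamma=-\nu$, then $C_4$ is independent of $r_1$ and $\delta$.

### 5.2 Wasserstein stability

The first inequality below is the estimate of Fournier–Guérin [6]. The tools of Section 2 give a short proof.

**Lemma 12.** Let $-\nu\le\gamma\le0$. Let $f,g$ be weak solutions with $J(f_t)+J(g_t)\le\bar J(t)$, where $\bar J$ is continuous on $(0,T]$. Put $W(t)=W_2^2(f_t,g_t)$. For $0<t_1<t_2\le T$,
$$W(t_2)\le W(t_1)\exp\Big(C\int_{t_1}^{t_2}\bar J\,dt\Big),\qquad W(t_2)\le W(t_1)+C'\int_{t_1}^{t_2}\big(1+\bar J^{1/2}\big)\,dt.$$
Here $C$ depends only on the kernel, and $C'$ also on the energies.

*Proof.* Let $T_n(t)$ be the optimal transport cost between $f_t$ and $g_t$ for $c_n=\min(|v-w|^2,n)$. It is continuous in $t$. By uniform integrability of the energies, there are numbers $\epsilon_n\to0$, independent of $t\le T$, such that every optimal coupling $\pi$ satisfies
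$$T_n\le W\le\int|u|^2d\pi\le T_n+\epsilon_n.$$

Kantorovich duality gives bounded functions $a,b$ with $a(v)+b(w)\ge-c_n(v,w)$ and equality $\pi$-almost everywhere. We may take $a=\sup_w(-c_n(\cdot,w)-b(w))$, and symmetrically for $b$. Both are then semiconvex of order $0$. By Lemma 5,
$$\partial^-T_n\le-\iint\big[\mathcal La(v,v_*)+\mathcal Lb(w,w_*)\big]\,d\pi\,d\pi.$$
For $\pi$-almost every $(v,w)$,
$$a(v)+b(w)-a(v')-b(w')\le c_n(v',w')-c_n(v,w)\le\mathbf 1_{|u|^2<n}\big(|v'-w'|^2-|u|^2\big).$$

Apply Lemma 4(b) with $\theta_0=\pi/2$, $\xi=r^{\gamma/2}$ and $\tilde\xi=\tilde r^{\gamma/2}$. If $r\le\tilde r$, then $0\le\xi-\tilde\xi\le\xi(1-r/\tilde r)$, and symmetrically otherwise. Hence $Z\le C(r^\gamma+\tilde r^\gamma)(|u|^2+|u_*|^2)$, and
$$\partial^-T_n\le C\bar J\,(T_n+\epsilon_n).$$

Alternatively, use the cruder bound $\Delta\le2|u|(S^2r+\tilde S^2\tilde r)+2S^2r^2+2\tilde S^2\tilde r^2$. We have $\iint r^{2+\gamma}d\pi\,d\pi\le C'$, and by Cauchy–Schwarz $\iint|u|r^{1+\gamma}d\pi\,d\pi\le C'\bar J^{1/2}$. The same holds for $\tilde r$. This gives
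$$\partial^-T_n\le C'\big(1+\bar J^{1/2}\big).$$
Integrate both inequalities and let $n\to\infty$. ∎

### 5.3 Proofs of Theorem 2 and of Theorem 1 for $\gamma\le0$

For $\gamma=0$, Lemma 12 with $\bar J=2$ recovers the known uniqueness.

**The range $-\nu<\gamma<0$.** Suppose first that one datum is a Dirac mass. By the conservation laws, the corresponding solution is stationary and $W_2(f_t,g_t)$ is constant.

Otherwise, conservation of the variance shows that no $f_t$ or $g_t$ is a Dirac mass. The families $\{f_t\}_{t\le T}$ and $\{g_t\}_{t\le T}$ are weakly compact, so both satisfy (24) for some $r_1>0$ and $\delta<1$. Proposition 11 gives the non-concentration estimate in Theorem 2.

By (29) we may take $\bar J=Ct^{\gamma/\nu}$, which is integrable at $0$. Letting $t_1\downarrow0$ in Lemma 12 gives the stability estimate, and hence uniqueness.

**The endpoint $\gamma=-\nu$.** For data of finite energy and entropy, Villani [23] constructed a global weak solution $f$ that has a density at every time. Let $g$ be any weak solution with the same datum. The set of times at which they agree is closed. So it suffices to show that two solutions starting from the same atomless measure agree for a short time.

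Let $\delta\le\delta_*$. Since the datum has no atoms, weak continuity gives $r_1,T>0$ such that both solutions satisfy (24). By (29), we may take
$$\bar J(t)=2C_3+2C_4\,\delta^{1-\nu/\lambda}/t.$$
Choose $\delta$ so small that $2CC_4\delta^{1-\nu/\lambda}\le1/4$, where $C$ is the constant in Lemma 12.

The second inequality of that lemma gives $W(t_1)=O(t_1^{1/2})$. For fixed $t\le T$, the first then gives
$$W(t)\le e^{2CC_3T}(t/t_1)^{1/4}\,W(t_1)=O(t_1^{1/4}).$$
Letting $t_1\downarrow0$ proves $f_t=g_t$. ∎

## 6. Proof of Theorem 3

Fix $p\in(\gamma+\nu,2+\gamma)$, and a sequence $(\phi_i)$ in $C_c^2$ that is dense for the $C^2$ norm. For a measurable path $(\mu_t)_{t\le T}$ in $\mathcal P_2$, define
$$\mathcal R_i(\mu)=\sup_{t\le T}\Big|\int\phi_i\,d(\mu_t-\mu_0)-\int_0^t\!\!\iint\mathcal A\phi_i\,d\mu_\tau d\mu_\tau\,d\tau\Big|.$$

**Claim.** For all $\epsilon,K>0$ there is an integer $n$ with the following property. If $\mu$ has constant energy and
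$$\int_0^TM_p(\mu_t)\,dt\le K,\qquad W_2(\mu_0,f_0)\le\frac1n,\qquad\max_{i\le n}\mathcal R_i(\mu)\le\frac1n,$$
then $\sup_{t\le T}W_2(\mu_t,f_t)\le\epsilon$.

Suppose not, and take a counterexample $\mu^n$ for each $n$. By (5) and $p>\gamma+\nu$, each $\mathcal A\phi_i$ is uniformly integrable under the measures $\mu_t^n\otimes\mu_t^n\,dt$. In particular, the time integrals in $\mathcal R_i(\mu^n)$ are equicontinuous in $t$.

By tightness and the Arzelà–Ascoli theorem, a subsequence converges weakly, uniformly in $t$, to a weakly continuous path $\mu$ with $\mu_0=f_0$. Fatou's lemma gives $M_2(\mu_t)\le M_2(f_0)$ and $\int_0^TM_p(\mu_t)\,dt\le K$.

Uniform integrability lets us pass to the limit in (6) for each $\phi_i$. By density and truncation, (6) then holds for all $\phi\in C_b^2$. Theorem 1 gives $\mu=f$.

Along the subsequence, if $t_n\to t$, then $\mu^n_{t_n}\to f_t$ weakly and the energies converge. The convergence therefore holds in $W_2$. Since $f$ is $W_2$-continuous, this contradicts the choice of $\mu^n$ and proves the claim.

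**Part 1.** Weak solutions have constant energy and $\mathcal R_i=0$. The bound on $\int_0^TM_p\,dt$ follows from (11) if $\gamma>0$, and from the energy bound if $\gamma\le0$. The claim applies.

**Part 2.** Condition on the event $M_2(\mu^N_0)\le M_2(f_0)+1$. Its probability tends to $1$, and the conditioning preserves the martingale property.

For $\phi\in C_b^2$ and $F=\int\phi\,d\mu^N$, we have $\mathcal G_NF=\iint\mathcal A\phi\,d\mu^Nd\mu^N$. If $\gamma>0$, take $\phi=\phi_R$ and apply Lemma 6 in expectation. As in the proof of (11), this gives
$$\sup_N\ \mathbb E\int_0^TM_p(\mu^N_t)\,dt<\infty.$$
For $\gamma\le0$ the same bound follows from conservation of energy.

A collision changes $F$ by at most $C_\phi N^{-1}\min(1,\theta|z|)$. The martingale associated with $F$ therefore has predictable quadratic variation at most $C_\phi N^{-1}\int_0^TM_{\gamma+\nu}(\mu_t^N)\,dt$. Doob's inequality gives
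$$\mathbb E\,\mathcal R_i(\mu^N)^2\le C_i/N.$$
The claim and Markov's inequality now yield
$$\limsup_{N\to\infty}\ \mathbb P\Big(\sup_{t\le T}W_2(\mu^N_t,f_t)>\epsilon\Big)\le C/K.$$
Letting $K\to\infty$ finishes the proof. ∎
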